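\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\sgn}{sgn}
\title[Blow-up for the critical gKdV equation on the circle]
{Finite-time blow-up for the mass-critical generalized
Korteweg--de Vries equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 35B44, 35B40, 35C08}
\keywords{Generalized Korteweg--de Vries equation, periodic problem,
critical mass, finite-time blow-up, terminal-value construction}
\begin{document}
\begin{abstract}
We prove that smooth solutions of the focusing quintic Korteweg--de Vries
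equation on a circle of length \(L\) can blow up in finite time, and we
find the mass threshold. Let \(m\) be the mass of the ground state on the
line. Solutions with integral \(\mu\) and mass below \(m+\mu^2/L\) are
global and bounded in \(H^1\), and so are all solutions of mass \(m\).
At every mass above \(m+\mu^2/L\) and at every energy, some smooth solution
blows up with \(\|u_x(t)\|_{L^2}\) of order \((T-t)^{-2/5}\).
We also construct solutions of mass exactly \(2m\), made of two bubbles of
opposite signs, which turn around the circle infinitely many times and
blow up at the rate \((T-t)^{-2/3}\). Each bubble is driven by the shelf
that its image leaves behind. The conservation laws determine the profiles
to all orders. They also make the Hessian positive and slowly varying
modulo translations in space and time, so that no monotonicity formula is
needed.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

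This paper concerns real solutions of the focusing quintic
Korteweg--de Vries equation
\begin{equation}\label{eq:gkdv}
 \partial_tu+\partial_x(\partial_x^2u+u^5)=0,
 \qquad x\in\T_L=\R/L\mathbb Z .
\end{equation}
Three quantities are constant along a regular solution:
\[
 \mu(u)=\int_{\T_L}u,\qquad M(u)=\int_{\T_L}u^2,\qquad
 E(u)=\frac12\int_{\T_L}u_x^2-\frac16\int_{\T_L}u^6 .
\]
On the line the equation has the solitary wave \(Q(x-t)\), where
\[
 Q(y)=3^{1/4}\cosh^{-1/2}(2y),\qquad -Q''+Q-Q^5=0 .
\]
Its energy is zero. We put \(m=\int_\R Q^2\) and \(I=\int_\R Q\).
The sharp inequality \cite{Weinstein83}
\begin{equation}\label{eq:GN}
 \frac13\int_\R v^6\le\frac1{m^2}\Big(\int_\R v^2\Big)^2\int_\R v_x^2,
 \qquad v\in H^1(\R),
\end{equation}
excludes blow-up on the line at masses below \(m\).

Our aim is to decide whether periodic solutions blow up, and at which
masses. The computations of Bona, Dougalis, Karakashian and McKinney
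\cite{BDKM95}, which pointed to singularities for generalized KdV
equations, were made for the periodic problem. The rigorous theory of the
critical equation that followed is set on the line, and we know of no
earlier proof of blow-up for \eqref{eq:gkdv}. For \(\lambda>0\), let
\[
 \mathcal Q_\lambda(x)=\lambda^{-1/2}\sum_{j\in\mathbb Z}
            Q\Big(\frac{x-jL}\lambda\Big).
\]

\begin{theorem}\label{thm:main}
Let \(L>0\), \(c>0\), and let \(\mu_0,M_0,E_0\) be real numbers with
\[
 M_0>m+\mu_0^2/L .
\]
There are \(T>0\) and a solution \(u\in C^\infty([0,T)\times\T_L)\) of
\eqref{eq:gkdv} with \(\mu(u)=\mu_0\), \(M(u)=M_0\), \(E(u)=E_0\), and
\[
 \|u_x(t)\|_{L^2}\sim c^{-1}\|Q'\|_{L^2(\R)}\,(T-t)^{-2/5}
 \qquad(t\uparrow T).
\]
Moreover, for some \(\lambda(t)\sim c\,(T-t)^{2/5}\) and \(x(t)\to0\),
\[
 u(t)-\mathcal Q_{\lambda(t)}(\cdot-x(t))\longrightarrow u^*
 \quad\hbox{in }L^2(\T_L).
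\]
The function \(u^*\) is smooth away from the origin, where it has the
one-sided limits \(u^*(0^\mp)=\pm Ic^{5/2}/10\).
\end{theorem}

The lower bound on the mass cannot be reduced.

\begin{proposition}\label{prop:bounded}
A solution of \eqref{eq:gkdv} with datum \(u_0\in H^1(\T_L)\) is global
and bounded in \(H^1\) in each of the following cases:
\begin{enumerate}
\item[(a)] \(M(u_0)<m+\mu(u_0)^2/L\);
\item[(b)] \(M(u_0)=m\);
\item[(c)] \(u_0(\cdot+L/2)=-u_0\) and \(M(u_0)<2m\).
\end{enumerate}
\end{proposition}

Thus a periodic blow-up solution of mass \(M\) exists if and only if
\(M>m\). In particular there is none of minimal mass, in contrast with the
line. The only values of \((\mu,M,E)\) left undecided are those with
\(M=m+\mu^2/L\) and \(\mu\ne0\). We make no claim about the stability of
the solutions constructed here.

The periodic Cauchy problem at low regularity was first studied by
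Bourgain \cite{Bourgain93}. Staffilani \cite{Staffilani97} treated
\(H^1\) data, and Colliander, Keel, Staffilani, Takaoka and Tao
\cite{CKSTT04} proved local well-posedness in \(H^s(\T_L)\) for
\(s\ge1/2\). An \(H^1\) solution therefore continues as long as its
\(H^1\) norm is bounded. For the construction we only need the classical
energy method \cite{Kato79}: a smooth datum has a unique smooth solution,
which persists while its \(H^2\) norm is bounded.

On the line, Merle \cite{Merle01} proved that solutions with negative
energy and mass slightly above \(m\) blow up in finite or infinite time.
Martel and Merle \cite{MM02} showed that the time is finite when the datum
decays on the right. Martel, Merle and Rapha\"el described the stable
regime with rate \((T-t)^{-1}\) \cite{MMR14}, the blow-up solution of mass
\(m\) \cite{MMR15a}, and exotic regimes produced by slowly decaying tails
\cite{MMR15b}. Solutions with several bubbles were built by Combet and
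Martel \cite{CM18}. Lan and Yuan \cite{LY26} obtained infinite-time
blow-up from the strong interaction of two bubbles of opposite signs.
In these works the bubbles escape to \(+\infty\), and the radiation is
controlled with monotone weights, which express that it never comes back.
A circle carries no such weight.

The nearest earlier result to Theorem~\ref{thm:main} is due to Martel and
Pilod \cite{MP21}. They constructed \(H^1(\R)\) solutions which blow up at
a finite point with the rate \((T-t)^{-2/5}\) and leave a discontinuous
residue; further finite-point rates are obtained in \cite{MP26}. The rate
in Theorem~\ref{thm:main} and the first corrector of our profile are
theirs. Their profile has finite order, and their remainder is estimated
by a variant of the weighted functional of \cite{MMR14}. We need a profile
of infinite order and a different estimate.

For Schr\"odinger equations, blow-up on a torus can be obtained by cutting
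off an explicit Euclidean solution \cite{BGT03}. The starting point of the
present paper is another construction, due to Chen \cite{Chen26}, of a
solution of the cubic Schr\"odinger equation on \(\T^2\) which concentrates
in infinite time. We take three ideas from it. A bubble can be driven by
its own periodic images. The exact values of the mass and the energy select
the law of concentration. With the scale as independent variable, the
Hessian on a moving constrained space controls the terminal-value problem
with a polynomial loss. The last step uses no dispersion, which is why it
can replace the monotone weights. Solving from terminal data and passing to
a limit goes back to \cite{Merle90,Martel05,RS11}. Compensating a
polynomial loss by a very small source is also a known device; see
\cite{BW97,KST08}.

\subsection*{The construction and a collapse driven by the images}

A bubble of scale \(\lambda=\eta^2\) moves with speed \(\lambda^{-2}\) and
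has integral \(I\eta\). It can only shrink by changing the level of the
solution around it. Finite energy forces the levels ahead of it and behind
it to be opposite at leading order. Call them \(-a\) and \(a\).
Conservation of the integral then gives the formal law
\begin{equation}\label{intro:law}
 I\,\frac{d\eta}{dx}=-2a,\qquad \frac{dx}{dt}=\eta^{-4}.
\end{equation}
If \(a\) is a positive constant, \(\eta\) vanishes after a finite distance.
This is the regime of \cite{MP21} and of Theorem~\ref{thm:main}.

On the circle the level need not be supplied from outside. Suppose that
\(u(x+L/2)=-u(x)\). The shelf left behind by one bubble is then exactly the
one that its negative image needs in order to shrink. Expanding the action
gives
\[
 \lambda^2E+\tfrac12(M-2m)\approx\tfrac12La^2 .
\]
At mass \(2m\) this selects \(a=\lambda\sqrt{2E/L}\), and
\eqref{intro:law} leads to a new regime.

\begin{theorem}\label{thm:winding}
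For every \(L>0\) and \(E_0>0\), there are \(T>0\) and a solution
\(u\in C^\infty([0,T)\times\T_L)\) of \eqref{eq:gkdv} with
\[
 u(t,x+L/2)=-u(t,x),\qquad M(u)=2m,\qquad E(u)=E_0,
\]
such that, as \(t\uparrow T\),
\[
 \big\|u(t)-\mathcal Q_{\lambda(t)}(\cdot-x(t))
  +\mathcal Q_{\lambda(t)}(\cdot-x(t)-L/2)\big\|_{H^1(\T_L)}
  \longrightarrow0,
\]
where
\[
 \lambda(t)\sim\Big(\frac{72E_0}{I^2L}\Big)^{1/3}(T-t)^{2/3},
 \qquad x'(t)=\lambda(t)^{-2}.
\]
\end{theorem}

Here \(x(t)\) grows like \((T-t)^{-1/3}\). The bubbles pass every point
infinitely often, and no residue is left. By
Proposition~\ref{prop:bounded}(c), the mass \(2m\) is minimal in this
symmetry class.

Two features of \eqref{eq:gkdv} prevent a direct use of the argument in
\cite{Chen26}. First, the interaction through the shelf is a power of
\(\lambda\), so the profile has to be computed to all orders. Each order
has a solvability condition. We show that it holds automatically once the
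energy has been given its exact value at the preceding orders. Second, the
generalized kernel of the linearized flow contains functions which do not
decay, and there is no symplectic projection onto localized directions.
We instead take the quotient by the translations in space and time. The
Hessian sends their generators into the span of the gradients of the mass
and the energy, up to an error as small as the rate of change of the scale.
The two conservation laws then remove the large terms from the derivative
of the constrained energy.

The profiles are built in Section~\ref{sec:profile}.
Section~\ref{sec:terminal} turns them into exact solutions and proves both
theorems. Proposition~\ref{prop:bounded} is proved in
Section~\ref{sec:global}.

\section{Periodic profiles with prescribed energy}\label{sec:profile}

The map \(u(t,x)\mapsto u(-t,-x)\) preserves \eqref{eq:gkdv}. We may
therefore place the singularity at \(t=0\) and work with small \(t>0\).
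Two regimes are treated together:
\[
 \hbox{periodic: }(\kappa,\ell,\varsigma)=(0,L,1),\qquad
 \hbox{antiperiodic: }(\kappa,\ell,\varsigma)=(2,L/2,-1).
\]
Profiles and errors satisfy \(v(\xi+\ell)=\varsigma v(\xi)\). Up to
Section~\ref{sec:proofs}, the quantities \(M\), \(E\), the norms, and the
\(L^2\) pairing \(\langle\cdot,\cdot\rangle\) of such functions are taken
over the cell \(|\xi|\le\ell/2\). A product of two of them is
\(\ell\)-periodic, so integration by parts gives no boundary term.
Functions of the rescaled variable \(y\) are paired on \(\R\). We write
\[
 e(v)=\tfrac12(v')^2-\tfrac16v^6,\qquad E'(v)=-v''-v^5,\qquad
 E''(v)=-\partial^2-5v^4 ,
\]
where derivatives refer to the space variable of \(v\).

The independent variable is \(\eta\in(0,\eta_0]\), with \(\eta_0\) small.
Let \(p\) be smooth on \([0,\eta_0]\), with
\(p(\eta)=p_*\eta^\kappa(1+O(\eta))\) and \(p_*>0\). Set
\begin{equation}\label{prof:clock}
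 \lambda=\eta^2,\qquad b=\eta p,\qquad
 t(\eta)=\int_0^\eta\frac{s^4\,ds}{p(s)},\qquad \sigma'(\eta)=\frac1{p(\eta)},
\end{equation}
with \(\sigma(0)=0\) in the periodic regime. Then
\(d\sigma/dt=\lambda^{-2}\), and
\(u(t(\eta),x)=v(\eta,x-\sigma(\eta))\) satisfies
\begin{equation}\label{prof:F}
 \lambda^2\big(u_t+\partial_x(u_{xx}+u^5)\big)
 =\mathcal F(v):=p\,v_\eta-\partial_\xi\big(v+\lambda^2E'(v)\big).
\end{equation}
We put \(y=\xi/\lambda\), \(h_\lambda(\xi)=\eta^{-1}h(\xi/\lambda)\), and
\(D=\eta\partial_\eta\) at fixed \(\xi\). A function of \((\eta,\xi)\) is
\emph{flat} if each of its derivatives is \(O(\eta^n)\) for every \(n\).
It is \emph{tempered} if each derivative is \(O(\eta^{-C})\) for some
\(C\). In both definitions the bounds are uniform in \(\xi\) and include
the derivative of order zero.

\subsection{The ground state and the inner equation}

Let \(\mathcal L=-\partial_y^2+1-5Q^4\) and
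\(\Lambda=\frac12+y\partial_y\). We use the following facts from
\cite[Lemma~2.1]{MMR14}; see also \cite[Lemma~2.1]{MP21}. The operator
\(\mathcal L\) has essential spectrum \([1,\infty)\) and kernel \(\R Q'\).
One has \(\mathcal L\Lambda Q=-2Q\) and \(\langle Q,\Lambda Q\rangle=0\).
For some \(\nu>0\) and all \(v\in H^1(\R)\),
\begin{equation}\label{prof:coercive}
 \langle\mathcal Lv,v\rangle\ge\nu\|v\|_{H^1}^2
 -\nu^{-1}\big(\langle v,Q\rangle^2+\langle v,y\Lambda Q\rangle^2
                +\langle v,\Lambda Q\rangle^2\big).
\end{equation}
Let \(\mathcal S\) be the Schwartz class, and let \(\mathcal Z\) be the
space of smooth functions whose derivative lies in \(\mathcal S\).
Put \(q=I/4\). The two functions \(A\) and \(B\) below appear in
\cite{MP21}.

\begin{lemma}[Bounded solutions]\label{prof:inner}
If \(h\in\mathcal S\) and \(\langle h,Q\rangle=0\), then
\((\mathcal L\psi)'=h\) for some \(\psi\in\mathcal Z\). There are an odd
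\(A\in\mathcal Z\) and an even \(B\in\mathcal Z\) with
\[
 (\mathcal LA)'=\Lambda Q,\quad A(\pm\infty)=\mp q,\qquad
 \mathcal LB=1,\quad B(\pm\infty)=1,\quad\langle B,Q\rangle=q .
\]
\end{lemma}

\begin{proof}
Let \(H\in\mathcal Z\) be orthogonal to \(Q'\). Then
\(H-\mathcal LH=H''+5Q^4H\) belongs to \(\mathcal S\) and is orthogonal to
\(Q'\). By the Fredholm alternative it equals \(\mathcal Lv\) with
\(v\in H^2\). Elliptic regularity gives \(Q^4v\in\mathcal S\), and
inverting \(1-\partial_y^2\) gives \(v\in\mathcal S\). Thus
\(\mathcal L(H+v)=H\), and \(H+v\) has the same limits as \(H\). If \(H\)
is even or odd, we can take \(v\) of the same parity.

Apply this to \(H=\int_0^yh\), to \(H=\int_0^y\Lambda Q\), and to \(H=1\).
The limits of \(A\) follow from \(\int\Lambda Q=-I/2\). Finally,
\(\langle B,Q\rangle=-\frac12\langle\mathcal LB,\Lambda Q\rangle=q\).
\end{proof}

\subsection{Two-scale profiles}

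Fix a smooth \(\chi\) equal to \(0\) for \(y\le-1\) and to \(1\) for
\(y\ge1\). Let \(\mathcal C=C^\infty([0,\eta_0];\mathcal S)\). Let
\(\mathcal B\) be the set of functions on the cell of the form
\[
 \Psi=h_0(\eta,y)+\chi(y)h_+(\eta,\xi)+(1-\chi(y))h_-(\eta,\xi),
 \qquad h_0\in\mathcal C,\quad h_\pm\in C_c^\infty([0,\eta_0]\times\R).
\]
For such a function put \(\Psi^0(\xi)=h_\pm(0,\xi)\) for \(\pm\xi>0\).
Multiplication by \(h_\pm(\eta,\eta^2y)\) preserves \(\mathcal C\), and
\(\chi'\), \(\chi(1-\chi)\) have compact support. Hence \(\mathcal B\) is
an algebra of bounded tempered functions, stable under \(D\) and
\(\lambda\partial_\xi\). An element of \(\mathcal C\) has norm \(O(\eta)\)
in \(L^2(d\xi)\). Therefore
\begin{equation}\label{prof:B}
 \|D\Psi\|_2+\|\lambda\Psi_\xi\|_2+\|\Psi-\Psi^0\|_2\lesssim\eta
 \qquad(\Psi\in\mathcal B).
\end{equation}

A \emph{profile} is a triple \((p,f,\Phi)\), with \(p\) as above, such that:
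\begin{itemize}
\item \(f\in C_c^\infty([0,\eta_0]\times\R)\), \(f=O(\eta^\kappa)\), and
\(\mathcal F(f)\) is flat for \(-\ell\le\xi\le2\ell\);
\item \(\Phi\in\mathcal C\), \(\Phi=Q+O(\eta^{1+\kappa})\), and
\(\Phi=0\) for \(\eta^2|y|\ge\ell/4\).
\end{itemize}
The function \(f\) describes the solution on the arc \(0<\xi<\ell\) between
a bubble and its next image. The support condition on \(\Phi\) is obtained
by multiplying by a cutoff in \(\eta^2y\). This does not change the Taylor
series of \(\Phi\) at \(\eta=0\), and it will be done without mention.
Define
\begin{equation}\label{prof:ansatz}
 \begin{gathered}
 F_+=\eta f(\eta,\lambda y),\qquad
 F_-=\varsigma\eta f(\eta,\ell+\lambda y),\\
 W=\Phi+\chi F_++(1-\chi)F_-,\qquad
 V(\eta,\xi)=\eta^{-1}W(\eta,\xi/\lambda)\quad(|\xi|\le\ell/2).
 \end{gathered}
\end{equation}
Near \(\xi=\ell/2\) we have \(V=f\), and near \(\xi=-\ell/2\) we have
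\(V=\varsigma f(\cdot+\ell)\). So \(V\) extends to a smooth tempered
function with \(V(\eta,\xi+\ell)=\varsigma V(\eta,\xi)\). Put
\[
 G=V+\lambda^2E'(V),\qquad Y_1=\lambda V_\xi,\qquad Y_2=-\tfrac12DV .
\]

\begin{lemma}[Size of a profile]\label{prof:size}
On the cell, \(V=Q_\lambda+\eta^\kappa\Psi\) and
\(G=\eta^\kappa\widetilde\Psi\), where
\(\Psi,\widetilde\Psi\in\mathcal B\) and
\(\|\widetilde\Psi-\Psi\|_2\lesssim\eta\). Consequently
\begin{gather}
 \|Y_1-(Q')_\lambda\|_2+\|Y_2-(\Lambda Q)_\lambda\|_2
  +\|\lambda^2E'(V)+Q_\lambda\|_2\lesssim\eta,\label{prof:close}\\
 \|\lambda^2V^4-Q^4(y)\|_\infty\lesssim\eta,\qquad
 \|D(\lambda^2V^4)\|_\infty\lesssim1,\label{prof:potential}\\
 \|DG-\kappa G\|_2\lesssim b.\label{prof:DG}
\end{gather}
\end{lemma}

\begin{proof}
By definition \(W=Q+\eta^{1+\kappa}\Psi\) with \(\Psi\in\mathcal B\). The
equation of \(Q\) gives \(G=\eta^\kappa\widetilde\Psi\) with
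\[
 \widetilde\Psi=\Psi-\lambda^2\Psi_{\xi\xi}
   -\eta^{-1-\kappa}\big((Q+\eta^{1+\kappa}\Psi)^5-Q^5\big).
\]
The second term is \(O(\eta)\) in \(L^2\) by \eqref{prof:B}. After
expansion, each part of the last term contains a factor \(Q(y)\) or a
factor \(\eta^4\), so it is also \(O(\eta)\). Now \eqref{prof:close} follows
from \eqref{prof:B}, \(DQ_\lambda=-2(\Lambda Q)_\lambda\) and
\(\lambda^2E'(V)=G-V\). The bounds \eqref{prof:potential} follow from
\(\lambda^2V^4=W^4\in\mathcal B\). Finally,
\(DG-\kappa G=\eta^\kappa D\widetilde\Psi\), and \(b\) is of order
\(\eta^{1+\kappa}\).
\end{proof}

In the variables \((\eta,y)\) one has \(\eta^3\mathcal F(V)=\mathcal P(W)\),
where
\[
 \mathcal P(W)=b(\eta W_\eta-2\Lambda W)+(W_{yy}-W+W^5)_y .
\]
The functions \(\mathcal P(F_\pm)\) are flat on the cell. Define the
\emph{residual}
\[
 \mathcal R=\mathcal P(W)-\chi\mathcal P(F_+)-(1-\chi)\mathcal P(F_-).
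\]
The terms of \(\mathcal R\) which do not contain \(\Phi\) cancel for
\(|y|\ge1\). Hence
\begin{equation}\label{prof:residual}
 \mathcal R\in\mathcal C,\qquad
 \mathcal F(V)-\eta^{-3}\mathcal R\ \hbox{ is flat}.
\end{equation}
The Taylor coefficients of \(\mathcal R\) at \(\eta=0\) can be computed
from \(\mathcal P(W)\) at each fixed \(y\). We want all of them to vanish.
By Lemma~\ref{prof:inner},
\begin{equation}\label{prof:start}
 W=Q-2p_*\eta^{1+\kappa}A+O(\eta^{2+\kappa})
 \quad\hbox{implies}\quad\mathcal R=O(\eta^{2+\kappa}).
\end{equation}

Let \(\delta\) denote the difference between the quantities attached to two
profiles. Suppose that, for some \(j\ge2+\kappa\) and at each fixed \(y\),
\begin{equation}\label{prof:change}
 \delta b=\beta\eta^j+O(\eta^{j+1}),\qquad
 \delta W=\eta^j\psi+O(\eta^{j+1}),\qquad\psi\in\mathcal Z .
\end{equation}
Since \(b=O(\eta)\) and \(W=Q+O(\eta)\), it follows that
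\begin{equation}\label{prof:deltaR}
 \delta\mathcal R=-\eta^j\big(2\beta\Lambda Q+(\mathcal L\psi)'\big)
                   +O(\eta^{j+1}).
\end{equation}

The rescaled energy \(\mathcal H(\eta)=\lambda^2E(V)\) is given by
\begin{equation}\label{prof:H}
 \mathcal H=\eta^4\int_0^\ell e(f)\,d\xi
 +\int_\R\big[e(W)-\mathbf 1_{y>0}\,e(F_+)-\mathbf 1_{y<0}\,e(F_-)\big]\,dy .
\end{equation}
On each half-line the bracket coincides with an element of \(\mathcal C\).
Thus \(\mathcal H\) is smooth on \([0,\eta_0]\), and the last integral can
be expanded under the integral sign. The same splitting shows that \(M(V)\)
is smooth on \([0,\eta_0]\). The next lemma converts information on the
energy into solvability.

\begin{lemma}[Solvability from the energy]\label{prof:solvable}
Let \(j\ge2+\kappa\). Suppose that \(\mathcal R=O(\eta^j)\), and that
\(\mathcal H-\eta^4E_1=O(\eta^{j-\kappa})\) for some constant \(E_1\).
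Then there is \(\psi_0\in\mathcal Z\) with the following property. For all
\(\beta,\beta'\in\R\), any change \eqref{prof:change} with
\begin{equation}\label{prof:psi}
 \psi=\psi_0-2\beta A+\beta'B
\end{equation}
produces a residual which is \(O(\eta^{j+1})\).
\end{lemma}

\begin{proof}
Write \(\mathcal R=\eta^jR_j+O(\eta^{j+1})\). We have
\(pV_\eta=G_\xi+\mathcal F(V)\) and \(\langle E'(V),G_\xi\rangle=0\).
Therefore, up to flat terms,
\[
 b(D-4)\mathcal H=\eta^6\langle E'(V),\mathcal F(V)\rangle
 =-\int_\R(W_{yy}+W^5)\mathcal R\,dy
 =-\eta^j\langle Q,R_j\rangle+O(\eta^{j+1}).
\]
The operator \(D-4\) annihilates \(\eta^4E_1\), and \(\mathcal H\) is smooth.
So the left-hand side is \(O(\eta^{1+\kappa}\eta^{j-\kappa})\), which forces
\(\langle Q,R_j\rangle=0\). Lemma~\ref{prof:inner} provides \(\psi_0\) with
\((\mathcal L\psi_0)'=R_j\). We conclude by \eqref{prof:deltaR}.
\end{proof}

At each order two numbers \(\beta,\beta'\) are thus free. They will be fixed
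by a matching condition and a conservation law. We shall use Borel's lemma:
any sequence in a Fr\'echet space is the Taylor sequence at zero of a smooth
function with values in that space.

\subsection{The periodic branch}

In this subsection \(\kappa=0\). Let \(g\in C_c^\infty(\R)\). The equation
determines the Taylor series in \(t\) of a solution with initial value
\(g\). By Borel's lemma there is a smooth \(z(t,x)\), compactly supported in
\(x\), which satisfies \(z(0,\cdot)=g\) and solves the equation to infinite
order at \(t=0\). Then
\begin{equation}\label{prof:outer}
 f(\eta,\xi)=z\big(t(\eta),\xi+\sigma(\eta)\big)
\end{equation}
has flat \(\mathcal F(f)\). In this way \((p,g,\Phi)\) determines a profile.
Put \(e_g=\int_0^Le(g)\).

\begin{proposition}\label{prof:periodic}
Let \(p_*>0\), \(E_*\in\R\), and let \(g_0\in C_c^\infty(\R)\) satisfy
\(g_0(0)=-g_0(L)=2qp_*\). There are \(p\), \(\Phi\), and a formal power
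series \(\widehat g\) with constant term \(g_0(0)\), such that the following
holds. If \(g\in C_c^\infty(\R)\) has the Taylor series \(\widehat g\) at
\(0\) and the same Taylor series as \(g_0\) at \(L\), then for the profile
\((p,g,\Phi)\) both \(\mathcal F(V)\) and \(E(V)-E_*-e_g\) are flat.
\end{proposition}

\begin{proof}
Let \(\mathcal K=\mathcal H-\eta^4(E_*+e_g)\). For each \(j\ge2\) we
construct a profile with
\begin{equation}\label{prof:induction1}
 \mathcal R=O(\eta^j),\qquad\mathcal K=O(\eta^j).
\end{equation}
For \(j=2\), take \(p=p_*\), \(g=g_0\), and
\(\Phi=Q-2p_*\eta\,(A+q(2\chi-1))\). The function \(A+q(2\chi-1)\) lies in
\(\mathcal S\), and \(W\) has the form \eqref{prof:start}. For
\(\psi\in\mathcal Z\), the first variation of \(\int e\) at \(Q\) is
\begin{equation}\label{prof:first-variation}
 \int_\R(Q'\psi'-Q^5\psi)=-\langle Q,\psi\rangle .
\end{equation}
Since \(Q\) has zero energy and \(A\) is odd, \eqref{prof:H} gives
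\(\mathcal K=O(\eta^2)\).

A \emph{change of order \(j\ge2\)} is one for which
\[
 \delta p=\beta\eta^{j-1}+O(\eta^j),\qquad
 \delta\Phi=\eta^j\varphi+O(\eta^{j+1}),\qquad
 \delta g=\gamma x^{j-1}+O(x^j)\ \hbox{ at }0,
\]
and \(\delta g\) vanishes to infinite order at \(L\). No condition is
imposed on \(\delta g\) elsewhere. We compute the effect of such a change.

By \eqref{prof:clock}, \(\delta\sigma\) and \(\delta t\) are \(O(\eta^j)\),
while \(\sigma=\eta/p_*+O(\eta^2)\) and \(t=O(\eta^5)\). The derivative
\(\partial_t^k\partial_x^lz(0,x)\) depends only on the derivatives of \(g\)
at \(x\) of order at most \(l+3k\). Hence
\begin{equation}\label{prof:deltaf}
 \begin{aligned}
 \delta f&=\gamma(\xi+\eta/p_*)^{j-1}+O\big((\eta+|\xi|)^j\big)
                       &&\hbox{near }(0,0),\\
 \delta f&=O\big((\eta+|\xi-L|)^j\big)&&\hbox{near }(0,L).
 \end{aligned}
\end{equation}
Thus \eqref{prof:change} holds with \(\psi=\varphi+\gamma p_*^{1-j}\chi\).
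Every \(\psi\in\mathcal Z\) with \(\psi(-\infty)=0\) has this form.

We claim that
\begin{equation}\label{prof:deltaK}
 \delta\mathcal K=-\eta^j\langle Q,\psi\rangle+O(\eta^{j+1}).
\end{equation}
At fixed \(y\) we have \(F_\pm=O(\eta)\) and \(\delta F_\pm=O(\eta^j)\). By
\eqref{prof:first-variation}, the last integral in \eqref{prof:H} therefore
changes by the right-hand side of \eqref{prof:deltaK}. For the first
integral we use the equation of \(f\). Up to a flat term,
\[
 p\,\frac d{d\eta}\int_0^Le(f)\,d\xi
 =\Big[e(f)+\eta^4\big(f_\xi\,\partial_\xi E'(f)+\tfrac12E'(f)^2\big)
                       \Big]_{\xi=0}^{\xi=L}.
\]
By \eqref{prof:deltaf} the right-hand side changes by \(O(\eta^{j-2})\). So
\(\int_0^Le(f)-e_g\), which vanishes at \(\eta=0\), changes by
\(O(\eta^{j-1})\). Its contribution to \(\delta\mathcal K\) is
\(O(\eta^{j+3})\), and \eqref{prof:deltaK} follows.

Assume \eqref{prof:induction1}. Lemma~\ref{prof:solvable} applies with
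\(E_1=E_*+e_g\). For \(\psi\) as in \eqref{prof:psi},
\[
 \langle Q,\psi\rangle=\langle Q,\psi_0\rangle+q\beta',\qquad
 \psi(-\infty)=\psi_0(-\infty)-2q\beta+\beta' .
\]
Choose \(\beta'\) so that \(\langle Q,\psi\rangle\) equals the coefficient of
\(\eta^j\) in \(\mathcal K\). Then choose \(\beta\) so that
\(\psi(-\infty)=0\). The corresponding change of order \(j\) gives
\eqref{prof:induction1} with \(j+1\) in place of \(j\).

Each Taylor coefficient of \(p\), of \(\Phi\), and of \(g\) at \(0\) is
modified only finitely many times. Let \(\widehat g\) be the limiting series
of \(g\), and take \(p,\Phi\) with the limiting series. For any \(g\) as in
the statement, \((p,g,\Phi)\) differs from the \(j\)-th profile by a change of
order \(j\). By \eqref{prof:deltaR} and \eqref{prof:deltaK} it satisfies
\eqref{prof:induction1} for every \(j\). With \eqref{prof:residual}, this
completes the proof.
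\end{proof}

\subsection{The antiperiodic branch}

Now \(\kappa=2\), and the levels on the two sides of the bubble come from the
same shelf. Let \(\phi(\eta)=2qp_*\eta^2+O(\eta^3)\) be smooth. Consider
\begin{equation}\label{prof:shelf}
 f_\xi=pf_\eta-\eta^4\partial_\xi E'(f),\qquad f(\eta,0)=\phi(\eta),
\end{equation}
for a formal series \(f=\sum_{n\ge2}\eta^nf_n(\xi)\). Since
\(p=O(\eta^2)\), the coefficient of \(\eta^n\) on the right involves only
\(f_2,\dots,f_{n-1}\). So there is a unique formal solution, and
\(f_2=2qp_*\). We multiply the \(f_n\) by a fixed cutoff equal to one on
\([-\ell,2\ell]\) and apply Borel's lemma. In this way \((p,\phi,\Phi)\)
determines a profile. In Lemma~\ref{prof:size} we then have
\(\Psi^0=2qp_*\sgn\xi\), and hence
\begin{equation}\label{prof:G}
 \|G-2qp_*\eta^2\sgn\xi\|_2\lesssim\eta^3 .
\end{equation}

\begin{proposition}\label{prof:antiperiodic}
Let \(p_*>0\) and \(E_*=2q^2p_*^2\ell\). There is a profile for which
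\(\mathcal F(V)\), \(E(V)-E_*\) and \(M(V)-m\) are flat.
\end{proposition}

\begin{proof}
Let \(\mathcal A(v)=\lambda^2E(v)+\frac12M(v)\) be the action. Its gradient
at \(V\) is \(G\). The function
\(\mathcal K=\mathcal A(V)-m/2-\eta^4E_*\) is smooth on \([0,\eta_0]\). For
each \(j\ge4\) we construct a profile with
\begin{equation}\label{prof:induction2}
 \mathcal R=O(\eta^j),\qquad\mathcal K=O(\eta^{j+1}).
\end{equation}
For \(j=4\), take \(p=p_*\eta^2\), \(\phi=2qp_*\eta^2\), and
\(\Phi=Q-2p_*\eta^3(A+q(2\chi-1))\). Then \eqref{prof:start} gives
\(\mathcal R=O(\eta^4)\). Expand the action of \(V=Q_\lambda+\eta^2\Psi\) on
the cell. The terms of degree zero and one in \(\Psi\) add up to \(m/2\),
with an exponentially small error. By \eqref{prof:B},
\[
 \mathcal A(V)=\frac m2+\frac{\eta^4}2\|\Psi\|_2^2+O(\eta^6)
              =\frac m2+2q^2p_*^2\ell\,\eta^4+O(\eta^5).
\]
This is \eqref{prof:induction2} for \(j=4\).

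Here a change of order \(j\ge4\) is one for which
\[
 \delta p=\beta\eta^{j-1}+O(\eta^j),\qquad
 \delta\phi=\gamma\eta^{j-1}+O(\eta^j),\qquad
 \delta\Phi=\eta^j\varphi+O(\eta^{j+1}).
\]
The recursion for \eqref{prof:shelf} gives
\(\delta f=\gamma\eta^{j-1}+O(\eta^j)\) on \([-\ell,2\ell]\). Thus
\eqref{prof:change} holds with \(\psi=\varphi+\gamma(2\chi-1)\). Every
\(\psi\in\mathcal Z\) with opposite limits at \(\pm\infty\) has this form.
Moreover \(\delta V=\eta^{j-1}\Psi_1\), with \(\Psi_1\in\mathcal B\) and
\(\Psi_1^0=\gamma\sgn\xi\). Since \(\eta V\) is bounded and \(2j-2\ge j+2\),
Taylor's formula and \eqref{prof:G} give
\begin{equation}\label{prof:deltaA}
 \delta\mathcal K=\langle G,\delta V\rangle+O(\eta^{2j-2})
   =2qp_*\ell\,\gamma\,\eta^{j+1}+O(\eta^{j+2}).
\end{equation}

Assume \eqref{prof:induction2}. From \(pV_\eta=G_\xi+\mathcal F(V)\) we get
\[
 D\mathcal K=4(\mathcal H-\eta^4E_*)
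             +\frac\eta p\langle G,\mathcal F(V)\rangle .
\]
Here \(\eta/p\lesssim\eta^{-1}\), \(\|G\|_2\lesssim\eta^2\), and
\(\|\mathcal F(V)\|_2\lesssim\eta^{j-2}\) by \eqref{prof:residual}. Hence
\begin{equation}\label{prof:H2}
 \mathcal H-\eta^4E_*=O(\eta^{j-1}),
\end{equation}
and Lemma~\ref{prof:solvable} applies. For \(\psi\) as in \eqref{prof:psi},
\[
 \psi(\pm\infty)=\psi_0(\pm\infty)\pm2q\beta+\beta' .
\]
Choose \(\beta'\) so that these limits are opposite. Then choose \(\beta\) so
that \(\gamma=\psi(+\infty)\) cancels, through \eqref{prof:deltaA}, the
coefficient of \(\eta^{j+1}\) in \(\mathcal K\). This gives
\eqref{prof:induction2} at the next order.

As before, Borel's lemma gives one profile which satisfies
\eqref{prof:induction2}, and hence \eqref{prof:H2}, for every \(j\). The
statement on the mass follows from
\(M(V)-m=2\mathcal K-2(\mathcal H-\eta^4E_*)\).
\end{proof}

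\section{The terminal-value problem}\label{sec:terminal}

Fix a profile, in either regime, for which \(\mathcal F=\mathcal F(V)\) is
flat. Let
\[
 U(t(\eta),x)=V(\eta,x-\sigma(\eta)),\qquad
 \mathfrak f=U_t+\partial_x(U_{xx}+U^5)=\lambda^{-2}\mathcal F .
\]
Since \(\partial_t=\lambda^{-2}(p\partial_\eta-\partial_\xi)\), the notions of
flat and tempered functions are the same in the variables \((t,x)\). We shall
find an exact solution which differs from \(U\) by a flat function.

\subsection{The Hessian and the two symmetries}

The Hessian of the action and the linearized operator are
\[
 \mathcal L_V=1+\lambda^2E''(V)=-\lambda^2\partial_\xi^2+1-5\lambda^2V^4,
 \qquad\mathcal T=p\partial_\eta-\partial_\xi\mathcal L_V .
\]
We use the norm \(\|v\|_{1,\lambda}^2=\|v\|_2^2+\|\lambda v_\xi\|_2^2\).
Choose smooth \(\ell\)-periodic functions with \(\zeta_1^2+\zeta_2^2=1\),
\(\zeta_1=1\) for \(|\xi|\le\ell/8\), and \(\zeta_1=0\) for
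\(\ell/4\le|\xi|\le\ell/2\). On the cell, define the tests
\[
 \Gamma_1=\zeta_1\,(y\Lambda Q)_\lambda,\qquad
 \Gamma_2=\zeta_1\,(\Lambda Q)_\lambda .
\]
By \eqref{prof:close}, parity, and
\(\langle Q',y\Lambda Q\rangle=\|\Lambda Q\|_2^2\),
\begin{equation}\label{term:matrix}
 \langle Y_i,\Gamma_j\rangle=\|\Lambda Q\|_2^2\,\delta_{ij}+O(\eta).
\end{equation}

\begin{lemma}[Constrained Hessian]\label{term:hessian}
For small \(\eta\), every \(\varepsilon\in H^1\) with
\(\langle\varepsilon,\Gamma_1\rangle=\langle\varepsilon,\Gamma_2\rangle=0\)
satisfies
\begin{gather}
 \langle\mathcal L_V\varepsilon,\varepsilon\rangle
 \ge c_0\|\varepsilon\|_{1,\lambda}^2
     -C\langle\varepsilon,\lambda^2E'(V)\rangle^2,\label{term:coercive}\\
 |\langle\varepsilon,\mathcal L_VY_1\rangle|
 +|\langle\varepsilon,\mathcal L_VY_2\rangle|
 \le C\big(b\|\varepsilon\|_2+|\langle\varepsilon,V\rangle|
      +|\langle\varepsilon,\lambda^2E'(V)\rangle|\big),\label{term:slow}
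\end{gather}
where \(c_0,C>0\) do not depend on \(\eta\).
\end{lemma}

\begin{proof}
We have
\(\sum_i\|\lambda(\zeta_i\varepsilon)_\xi\|_2^2
 =\|\lambda\varepsilon_\xi\|_2^2+O(\lambda^2)\|\varepsilon\|_2^2\).
Up to this error, the form and the squared norm are the sums of their values
on \(\zeta_1\varepsilon\) and \(\zeta_2\varepsilon\). By
\eqref{prof:potential}, the potential is \(O(\eta)\) on the support of
\(\zeta_2\). For \(\zeta_1\varepsilon\), replace the potential by \(5Q^4(y)\),
extend by zero, rescale, and apply \eqref{prof:coercive}. Two of the three
pairings vanish. By \eqref{prof:close}, the third is
\[
 \langle\varepsilon,\zeta_1Q_\lambda\rangle
 =-\langle\varepsilon,\lambda^2E'(V)\rangle+O(\eta)\|\varepsilon\|_2 .
\]
All errors are absorbed for small \(\eta\), which proves
\eqref{term:coercive}.

Differentiating \(G=V+\lambda^2E'(V)\) gives \(G_\xi=\mathcal L_VV_\xi\) and
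\(DG=\mathcal L_VDV+4\lambda^2E'(V)\). Since \(G_\xi=pV_\eta-\mathcal F\),
\[
 \mathcal L_VY_1=-2bY_2-\lambda\mathcal F,\qquad
 \mathcal L_VY_2=2\lambda^2E'(V)-\tfrac\kappa2G-\tfrac12(DG-\kappa G).
\]
The function \(Y_2\) is bounded in \(L^2\). So \eqref{term:slow} follows from
\eqref{prof:DG} and the definition of \(G\).
\end{proof}

The generators of the translations in space and time are
\begin{equation}\label{term:X}
 X_1=U_x=\lambda^{-1}Y_1,\qquad
 X_2=U_t=-\lambda^{-3}(Y_1+2bY_2).
\end{equation}
They span the same plane as \(Y_1,Y_2\). The change of basis and its inverse
are bounded by a power of \(\eta^{-1}\).

\begin{lemma}[Symmetries and conservation laws]\label{term:laws}
The functions \(\mathcal TX_i\), \(\langle X_i,V\rangle\) and
\(\langle X_i,E'(V)\rangle\) are flat for \(i=1,2\). If \(w\) is smooth and
\(\mathcal Tw=h\), then
\begin{equation}\label{term:conserved}
 \begin{split}
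 p\,\partial_\eta\langle w,V\rangle
   &=\langle h,V\rangle+\langle w,\mathcal F\rangle,\\
 p\,\partial_\eta\langle w,E'(V)\rangle
   &=\langle h,E'(V)\rangle+\langle w,E''(V)\mathcal F\rangle .
 \end{split}
\end{equation}
\end{lemma}

\begin{proof}
The operator \(\lambda^{-2}\mathcal T\) is the linearization of
\eqref{eq:gkdv} at \(U\). Hence \(\mathcal TX_1=\lambda^2\mathfrak f_x\) and
\(\mathcal TX_2=\lambda^2\mathfrak f_t\). Next, \(X_1=V_\xi\) and
\(X_2=\partial_\xi E'(V)+\mathfrak f\), while \(V_\xi\) and
\(\partial_\xi E'(V)\) are both orthogonal to \(V\) and to \(E'(V)\).

For \eqref{term:conserved}, substitute
\(pw_\eta=\partial_\xi\mathcal L_Vw+h\) and \(pV_\eta=G_\xi+\mathcal F\). The
remaining terms cancel because \(\mathcal L_VV_\xi=G_\xi\) and
\(\mathcal L_V\partial_\xi E'(V)=E''(V)G_\xi\). The second identity follows
from the first, since \(\partial_\xi E'(V)=E''(V)V_\xi\) and \(E''(V)\)
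commutes with \(\mathcal L_V\).
\end{proof}

\subsection{A linear estimate with polynomial loss}

A direct energy estimate for \(\mathcal T\) loses a factor \(e^{C/b}\). The
two lemmas reduce this to a fixed power of \(\eta\).

\begin{proposition}\label{term:linear}
There is \(K\) with the following property. Let \(n\ge K\), \(H\ge1\), and
\(0<\eta_1<\eta_2\le\eta_0\). Let \(w\) be smooth on \([\eta_1,\eta_2]\), with
\[
 w(\eta_1)=0,\qquad\|w\|_2\le1,\qquad\|\mathcal Tw\|_{H^1}\le H\eta^n .
\]
Then \(\|w\|_{H^1}\le C_nH\eta^{n-K}\) on this interval, with \(C_n\)
independent of \(\eta_1,\eta_2\).
\end{proposition}

\begin{proof}
Below, the exponents \(K_i\) and the constants \(C,C_1\) do not depend on
\(n\). We take \(K\) so large that all powers of \(\eta\) to be integrated are
positive. By \eqref{term:matrix} and \eqref{term:X}, there is a unique
decomposition
\[
 w=\alpha_1X_1+\alpha_2X_2+\varepsilon,\qquad
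 \langle\varepsilon,\Gamma_1\rangle=\langle\varepsilon,\Gamma_2\rangle=0 .
\]
Its components are smooth and vanish at \(\eta_1\), and
\(|\alpha_i|\le C\eta^{-K_1}\). Set
\(\widetilde h=\mathcal Tw-\sum\alpha_i\mathcal TX_i\) and
\[
 r=\|\widetilde h\|_{1,\lambda}+|\langle\varepsilon,V\rangle|
               +|\langle\varepsilon,\lambda^2E'(V)\rangle| .
\]
Integrate \eqref{term:conserved} from \(\eta_1\), and use the flatness
statements of Lemma~\ref{term:laws} to pass from \(w\) to \(\varepsilon\).
This gives
\begin{equation}\label{term:r}
 r\le C_nH\eta^{n-K_2}.
\end{equation}

Define \(a_1,a_2\) by \(\sum a_iY_i=-\lambda p\sum\alpha_i'X_i\). Since
\(\lambda p\,\partial_\eta=bD\),
\begin{equation}\label{term:eps}
 bD\varepsilon=\lambda\partial_\xi\mathcal L_V\varepsilon
               +a_1Y_1+a_2Y_2+\lambda\widetilde h .
\end{equation}
Pair this equation with \(\Gamma_j\). Orthogonality gives
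\(\langle D\varepsilon,\Gamma_j\rangle=-\langle\varepsilon,D\Gamma_j\rangle\).
The functions \(D\Gamma_j\) and \(\mathcal L_V\lambda\partial_\xi\Gamma_j\) are
bounded in \(L^2\). By \eqref{term:matrix},
\begin{equation}\label{term:a}
 |a_1|+|a_2|\le C(\|\varepsilon\|_2+r).
\end{equation}

Let \(\mathcal N=\langle\mathcal L_V\varepsilon,\varepsilon\rangle\). The
first term on the right of \eqref{term:eps} is orthogonal to
\(\mathcal L_V\varepsilon\). Hence
\[
 bD\mathcal N=b\langle(D\mathcal L_V)\varepsilon,\varepsilon\rangle
  +2\sum_ia_i\langle\varepsilon,\mathcal L_VY_i\rangle
  +2\langle\mathcal L_V\varepsilon,\lambda\widetilde h\rangle .
\]
By \eqref{prof:potential}, the forms of \(\mathcal L_V\) and of
\(D\mathcal L_V=-4\lambda^2\partial_\xi^2-5D(\lambda^2V^4)\) are bounded for
the norm \(\|\cdot\|_{1,\lambda}\). With \eqref{term:slow} and \eqref{term:a},
we obtain
\[
 bD\mathcal N\le C\big(b\|\varepsilon\|_{1,\lambda}^2
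                +r\|\varepsilon\|_{1,\lambda}+r^2\big).
\]
Divide by \(b\) and use \eqref{term:coercive}. The result is
\[
 D\mathcal N\le C_1\mathcal N+Cb^{-2}r^2,\qquad\mathcal N(\eta_1)=0 .
\]
Integrating the derivative of \(\eta^{-C_1}\mathcal N\), and using
\eqref{term:r} and \eqref{term:coercive} again, we find
\(\|\varepsilon\|_{1,\lambda}\le C_nH\eta^{n-K_3}\). By \eqref{term:a} and
\eqref{term:X}, \(|\alpha_i'|\le C_nH\eta^{n-K_4}\). One more integration
bounds \(\alpha_i\). Since the \(X_i\) are tempered, the proposition follows.
\end{proof}

\subsection{A terminal family bounded at every order}

For \(0<\eta_1<\eta_0\), let \(u\) be the smooth solution of \eqref{eq:gkdv}
with
\begin{equation}\label{term:data}
 u(t(\eta_1))=U(t(\eta_1)).
\end{equation}
By uniqueness it satisfies \(u(t,x+\ell)=\varsigma u(t,x)\). We follow it
towards larger \(\eta\), that is, away from the singular time. The error
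\(w=u-U\) solves
\begin{equation}\label{term:w}
 w_t+w_{xxx}+(aw)_x=-N_x-\mathfrak f,\qquad
 a=5U^4,\quad N=\sum_{i=2}^5\binom5iU^{5-i}w^i .
\end{equation}
In the moving frame this reads \(\mathcal Tw=-\lambda^2N_\xi-\mathcal F\).
Higher derivatives are estimated with a corrected energy, a standard tool for
equations of KdV type; compare \cite{Kwon08}.

\begin{lemma}\label{term:high}
For each \(k\ge2\) there are \(C_k,J_k\), independent of \(\eta_1\), such
that, as long as \(\|w\|_{H^2}\le1\),
\[
 \begin{split}
 \|w(\eta)\|_{H^k}^2\le{}&C_k\eta^{-J_k}\|w(\eta)\|_{H^{k-1}}^2\\
 &+C_k\int_{\eta_1}^\eta s^{-J_k}\big(\|w\|_{H^{k-1}}^2
   +\|w\|_{H^2}\|w\|_{H^k}^2+\|\mathfrak f\|_{H^k}\|w\|_{H^k}\big)(s)\,ds .
 \end{split}
\]
\end{lemma}

\begin{proof}
Write \(w_k=\partial_x^kw\) and
\[
 \mathcal E_k=\int w_k^2-\frac{2k+1}3\int a\,w_{k-1}^2 .
\]
We first keep only the left-hand side of \eqref{term:w}. Let \(\equiv\) denote
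equality up to \(O(\eta^{-J_k}\|w\|_{H^{k-1}}^2)\). Then
\[
 \frac d{dt}\int w_k^2=-2\int w_k\,\partial_x^{k+1}(aw)
            \equiv-(2k+1)\int a_xw_k^2 .
\]
Indeed, when at least two derivatives fall on \(a\), one integration by parts
removes \(w_k\). Similarly,
\[
 \frac d{dt}\int a\,w_{k-1}^2
 =-3\int a_xw_k^2+\int(a_t+a_{xxx})w_{k-1}^2
   -2\int a\,w_{k-1}\partial_x^k(aw)
 \equiv-3\int a_xw_k^2 .
\]
The terms of top order thus cancel in \(d\mathcal E_k/dt\).

For \(i\ge2\) and a smooth coefficient \(\rho\), Moser's commutator estimate
and an integration by parts in the term containing \(w_{k+1}\) give
\[
 \Big|\int w_k\,\partial_x^{k+1}(\rho w^i)\Big|
 \le C_k\|\rho\|_{W^{k+1,\infty}}\|w\|_{W^{1,\infty}}^{i-1}\|w\|_{H^k}^2 .
\]
Also \(\|N\|_{H^k}\le C_k\eta^{-J_k}\|w\|_\infty\|w\|_{H^k}\). Hence \(N\) and
\(\mathfrak f\) contribute the last two terms of the integrand in the
statement. We integrate from \(t(\eta_1)\), where \(\mathcal E_k=0\), and use
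that \(dt/d\eta\) is bounded.
\end{proof}

\begin{proposition}\label{term:existence}
If \(\eta_0\) is small enough, \eqref{eq:gkdv} has a smooth solution \(u\) on
\((0,t(\eta_0)]\times\T_L\) such that \(u(t,x+\ell)=\varsigma u(t,x)\) and
\begin{equation}\label{term:flat}
 \|u-U\|_{H^k}\le C_{k,n}\,\eta^n\qquad\hbox{for all }k,n .
\end{equation}
\end{proposition}

\begin{proof}
We first prove \eqref{term:flat} for the solutions \eqref{term:data}, with
constants independent of \(\eta_1\). Suppose that
\(\|w\|_{H^2}\le\min(1,H\eta^n)\) on an interval \([\eta_1,\eta_2]\). Then
\[
 \|\mathcal Tw\|_{H^1}\le\|N\|_{H^2}+\|\mathcal F\|_{H^1}
                       \le C_{n,H}\,\eta^{2n-K'},
\]
where \(K'\) does not depend on \(n\). For large \(n\),
Proposition~\ref{term:linear} gives
\(\|w\|_{H^1}\le C_{n,H}\eta^{2n-K'-K}\). Lemma~\ref{term:high} with \(k=2\)
then gives \(\|w\|_{H^2}^2\le C_{n,H}\eta^{3n-K''}\), again with \(K''\)
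independent of \(n\). So there is \(n_0\) such that, for \(n\ge n_0\),
\begin{equation}\label{term:improve}
 \|w\|_{H^2}\le\min(1,H\eta^n)\ \hbox{ on }[\eta_1,\eta_2]
 \quad\Longrightarrow\quad
 \|w\|_{H^2}\le C_{n,H}\,\eta^{n+1}\ \hbox{ there}.
\end{equation}

Reduce \(\eta_0<1\), once and for all, so that \(C_{n_0,1}\eta_0\le1/2\). By
\eqref{term:improve} and continuity, the bound \(\|w\|_{H^2}\le\eta^{n_0}\)
persists. Hence the solution exists on all of \([\eta_1,\eta_0]\). Iterating
\eqref{term:improve} on this interval proves \eqref{term:flat} for \(k=2\).
For \(k\ge3\), the coefficient \(s^{-J_k}\|w(s)\|_{H^2}\) in
Lemma~\ref{term:high} is now bounded. Gronwall's inequality and induction on
\(k\) give \eqref{term:flat} at every order, with the same \(\eta_0\).

Let \(\eta_1\to0\). On each compact subinterval of \((0,t(\eta_0)]\), the
solutions are bounded in every \(H^k\). By the equation, so are all their time
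derivatives. The Arzel\`a--Ascoli theorem gives a subsequence converging
smoothly on these intervals. The limit has the required properties.
\end{proof}

\subsection{The conserved quantities and the rates}\label{sec:proofs}

For the solution of Proposition~\ref{term:existence}, the conserved
quantities are the limits of those of \(V\) as \(\eta\to0\). By
\eqref{prof:clock},
\begin{equation}\label{term:rate}
 \lambda\sim\big((5-\kappa)p_*t\big)^{2/(5-\kappa)}\qquad(t\downarrow0).
\end{equation}
The solutions in the two theorems are \(u(T-t,-x)\), with \(T=t(\eta_0)\). The
centre \(x(t)\) is the value of \(-\sigma\) at time \(T-t\), so
\(x'=\lambda^{-2}\).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the periodic regime with \(p_*=c^{5/2}/5\), so that
\(2qp_*=Ic^{5/2}/10\). The map
\[
 \mathcal M(g)=\Big(\int_0^Lg,\ \int_0^Lg^2,\ e_g\Big)
\]
is smooth on \(H^1(0,L)\). On \([0,L]\), take
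\(g_0=\mu_0/L+g_1+\tau g_2\). Here \(g_1\) and \(g_2\ne0\) are smooth, have
zero integral, and have disjoint supports which do not cover \([0,L]\). We
choose \(g_1\) supported near the endpoints and small in \(L^2\), in such a
way that \(g_0(0)=-g_0(L)=2qp_*\). Since \(M_0-m>\mu_0^2/L\), we can choose
\(\tau\) so that \(\int_0^Lg_0^2=M_0-m\). Extend \(g_0\) to an element of
\(C_c^\infty(\R)\), and apply Proposition~\ref{prof:periodic} with
\(E_*=E_0-e_{g_0}\).

We need a function \(g\) with the Taylor series required there and with
\(\mathcal M(g)=\mathcal M(g_0)\). The functions \(1\), \(g_0\), \(E'(g_0)\)
are linearly independent on \((0,L)\). Indeed, \(g_0\) is not constant but is
constant on some interval, so it cannot solve an equation
\(g_0''+g_0^5=c_1+c_2g_0\). Hence there are
\(h_1,h_2,h_3\in C_c^\infty(0,L)\) on whose span the differential of
\(\mathcal M\) at \(g_0\) is invertible.

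Let \(g^\flat\) be smooth with Taylor series \(\widehat g\) at \(0\), and let
\(\theta\in C_c^\infty(\R)\) equal one near \(0\). Since
\(g^\flat(0)=g_0(0)\), the function
\(g_\epsilon=g_0+\theta(x/\epsilon)(g^\flat-g_0)\) tends to \(g_0\) in \(H^1\)
as \(\epsilon\to0\). For small \(\epsilon\), the implicit function theorem
gives \(g=g_\epsilon+\sum\tau_ih_i\) with \(\mathcal M(g)=\mathcal M(g_0)\).
This \(g\) has the required Taylor series at \(0\) and at \(L\).

Apply Proposition~\ref{term:existence} to the profile \((p,g,\Phi)\). By
Lemma~\ref{prof:size} and \eqref{prof:B}, \(V-Q_\lambda\) converges in \(L^2\)
of the cell to the periodic extension of \(g|_{(0,L)}\). The bubble has
integral \(O(\eta)\) and tends weakly to zero in \(L^2\). Hence
\[
 \mu(u)=\int_0^Lg=\mu_0,\qquad M(u)=m+\int_0^Lg^2=M_0,\qquad
 E(u)=E_*+e_g=E_0 .
\]
By \eqref{prof:close}, \(\lambda\|u_x\|_2\to\|Q'\|_2\). The rate follows from
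\eqref{term:rate}, and \(u^*(x)=g(L-x)\) for \(0<x<L\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:winding}]
Apply Propositions~\ref{prof:antiperiodic} and \ref{term:existence} with
\(p_*^2=8E_0/(I^2L)\). The circle consists of two cells, so
\[
 M(u)=2m,\qquad E(u)=2E_*=I^2Lp_*^2/8=E_0 .
\]
By \eqref{prof:B}, on the cell,
\[
 \|V-Q_\lambda\|_{H^1}\le\eta^2\|\Psi\|_2+\|\lambda\Psi_\xi\|_2\lesssim\eta .
\]
The other images of the bubble are exponentially small there. This proves the
convergence in \(H^1\). Finally, \eqref{term:rate} gives
\(\lambda\sim(9p_*^2)^{1/3}t^{2/3}\), which is the stated law.
\end{proof}

\section{Global bounds up to the threshold}\label{sec:global}

It remains to show that the masses in the two theorems are optimal. The
argument does not use the construction. A periodic \(H^1\) function which
vanishes somewhere can be cut at that point and extended by zero to the line.
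It therefore satisfies \eqref{eq:GN}, with integrals over \(\T_L\).

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
By the local theory \cite{Staffilani97,CKSTT04}, it suffices to bound
\(\|u_x\|_2\) in terms of the conserved quantities.

(a) The function \(v=u-\mu/L\) has zero mean, so it vanishes somewhere. Its
mass is \(M-\mu^2/L<m\). For each \(\epsilon>0\) we have
\(u^6\le(1+\epsilon)v^6+C_\epsilon(\mu/L)^6\). Hence
\[
 E(u)\ge\frac12\Big(1-(1+\epsilon)\frac{(M-\mu^2/L)^2}{m^2}\Big)\|u_x\|_2^2
        -C_\epsilon L(\mu/L)^6 ,
\]
and the coefficient is positive for small \(\epsilon\).

(b) By (a) we may assume \(\mu=0\). Let \(u_\pm\) be the positive and negative
parts of \(u\) at a fixed time. Their masses satisfy \(M_++M_-=m\). Changing
the sign of \(u\) if necessary, assume \(M_+\ge m/2\). Apply \eqref{eq:GN} to
each part, and use \(1-M_\pm^2/m^2\ge M_\mp/m\). This gives
\[
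 2mE(u)\ge M_-\|u_+'\|_2^2+M_+\|u_-'\|_2^2 .
\]
Since \(\mu=0\) and the circle has finite length,
\(LM_-\ge\|u_-\|_1^2=\|u_+\|_1^2\). On the other hand,
\(M_+\le\|u_+\|_1\|u_+\|_\infty\) and
\(\|u_+\|_\infty^2\le M_+^{1/2}\|u_+'\|_2\). Therefore
\(\|u_+\|_1^2\,\|u_+'\|_2\ge M_+^{3/2}\), and
\[
 2mE(u)\ge\frac1L\Big(\frac m2\Big)^{3/2}\|u_+'\|_2+\frac m2\|u_-'\|_2^2 .
\]
This bounds \(\|u_x\|_2\).

(c) The symmetry is preserved by the flow. At each time \(u\) has a zero
\(x_0\), and \(x_0+L/2\) is a zero as well. Apply \eqref{eq:GN} on the two arcs
between them, each of which carries the mass \(M/2<m\). We obtain
\(E(u)\ge\frac12\big(1-M^2/(4m^2)\big)\|u_x\|_2^2\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDKM95}
J.~L.~Bona, V.~A.~Dougalis, O.~A.~Karakashian and W.~R.~McKinney,
\emph{Conservative, high-order numerical schemes for the generalized
Korteweg--de Vries equation},
Philos. Trans. Roy. Soc. London Ser. A \textbf{351} (1995), 107--164.

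\bibitem{Bourgain93}
J.~Bourgain,
\emph{Fourier transform restriction phenomena for certain lattice subsets and
applications to nonlinear evolution equations. II. The KdV-equation},
Geom. Funct. Anal. \textbf{3} (1993), 209--262.

\bibitem{BW97}
J.~Bourgain and W.~Wang,
\emph{Construction of blowup solutions for the nonlinear Schr\"odinger
equation with critical nonlinearity},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{25} (1997), 197--215.

\bibitem{BGT03}
N.~Burq, P.~G\'erard and N.~Tzvetkov,
\emph{Two singular dynamics of the nonlinear Schr\"odinger equation on a plane
domain}, Geom. Funct. Anal. \textbf{13} (2003), 1--19.

\bibitem{Chen26}
X.~Chen,
\emph{Logarithmic concentration for the focusing cubic Schr\"odinger equation
on the two-dimensional torus}, preprint, arXiv:2610.00241, 2026.

\bibitem{CKSTT04}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao,
\emph{Multilinear estimates for periodic KdV equations, and applications},
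J. Funct. Anal. \textbf{211} (2004), 173--218.

\bibitem{CM18}
V.~Combet and Y.~Martel,
\emph{Construction of multibubble solutions for the critical gKdV equation},
SIAM J. Math. Anal. \textbf{50} (2018), 3715--3790.

\bibitem{Kato79}
T.~Kato, \emph{On the Korteweg--de Vries equation},
Manuscripta Math. \textbf{28} (1979), 89--99.

\bibitem{KST08}
J.~Krieger, W.~Schlag and D.~Tataru,
\emph{Renormalization and blow up for charge one equivariant critical wave
maps}, Invent. Math. \textbf{171} (2008), 543--615.

\bibitem{Kwon08}
S.~Kwon,
\emph{On the fifth-order KdV equation: local well-posedness and lack of
uniform continuity of the solution map},
J. Differential Equations \textbf{245} (2008), 2627--2659.

\bibitem{LY26}
Y.~Lan and X.~Yuan,
\emph{Construction of two-bubble blow-up solutions for the mass-critical gKdV
equations}, preprint, arXiv:2602.17457, 2026.

\bibitem{Martel05}
Y.~Martel,
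\emph{Asymptotic \(N\)-soliton-like solutions of the subcritical and critical
generalized Korteweg--de Vries equations},
Amer. J. Math. \textbf{127} (2005), 1103--1140.

\bibitem{MM02}
Y.~Martel and F.~Merle,
\emph{Blow up in finite time and dynamics of blow up solutions for the
\(L^2\)-critical generalized KdV equation},
J. Amer. Math. Soc. \textbf{15} (2002), 617--664.

\bibitem{MMR14}
Y.~Martel, F.~Merle and P.~Rapha\"el,
\emph{Blow up for the critical generalized Korteweg--de Vries equation. I:
Dynamics near the soliton}, Acta Math. \textbf{212} (2014), 59--140.

\bibitem{MMR15a}
Y.~Martel, F.~Merle and P.~Rapha\"el,
\emph{Blow up for the critical gKdV equation. II: Minimal mass dynamics},
J. Eur. Math. Soc. \textbf{17} (2015), 1855--1925.

\bibitem{MMR15b}
Y.~Martel, F.~Merle and P.~Rapha\"el,
\emph{Blow up for the critical gKdV equation. III: Exotic regimes},
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{14} (2015), 575--631.

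\bibitem{MP21}
Y.~Martel and D.~Pilod,
\emph{Finite point blowup for the critical generalized Korteweg--de Vries
equation}, arXiv:2107.00268, 2021.

\bibitem{MP26}
Y.~Martel and D.~Pilod,
\emph{Continuum of finite point blowup rates for the critical generalized
Korteweg--de Vries equation}, preprint, arXiv:2601.20801, 2026.

\bibitem{Merle90}
F.~Merle,
\emph{Construction of solutions with exactly \(k\) blow-up points for the
Schr\"odinger equation with critical nonlinearity},
Comm. Math. Phys. \textbf{129} (1990), 223--240.

\bibitem{Merle01}
F.~Merle,
\emph{Existence of blow-up solutions in the energy space for the critical
generalized KdV equation}, J. Amer. Math. Soc. \textbf{14} (2001), 555--578.

\bibitem{RS11}
P.~Rapha\"el and J.~Szeftel,
\emph{Existence and uniqueness of minimal blow-up solutions to an
inhomogeneous mass critical NLS},
J. Amer. Math. Soc. \textbf{24} (2011), 471--546.

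\bibitem{Staffilani97}
G.~Staffilani,
\emph{On solutions for periodic generalized KdV equations},
Internat. Math. Res. Notices \textbf{1997}, no.~18, 899--917.

\bibitem{Weinstein83}
M.~I.~Weinstein,
\emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates},
Comm. Math. Phys. \textbf{87} (1983), 567--576.

\end{thebibliography}
\end{document}
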